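\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{pro}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{fed}[teo]{Definition}
\newtheorem{rem}[teo]{Remark}
\newtheorem{exa}[teo]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\I}{\mathbb I}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}
\newcommand{\uno}{\mathbf 1}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\flux}{flux}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{\bf Wavelets are averages of wavelet sets:\\ a measurable Birkhoff theorem and Larson's problem}
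\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For an orthonormal wavelet $\psi\in L^2(\R^k)$ with an arbitrary real expansive dilation, we show that $|\hat\psi|^2$ is an average of indicator functions of wavelet sets. In particular, the support of $\hat\psi$ contains a wavelet set, which answers a question of Larson. For a general invertible dilation, such a representation exists if and only if $\psi$ satisfies Calder\'on's formula. Both results follow from a theorem on Bessel sequences generated by integer translations and an amenable group of dilations, which also covers multiwavelets and Parseval frames. The main tool is a measurable Birkhoff theorem: over any hyperfinite nonsingular equivalence relation, the squared moduli of the entries of a field of unitary matrices are an average of measurable permutations. This fails for general doubly stochastic fields. For unitary ones, the obstruction is removed by the integer in Kadison's Pythagorean theorem.
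\end{abstract}

\tableofcontents

\section{Introduction}

Let $A$ be an invertible real $k\times k$ matrix. A function $\psi\in L^2(\R^k)$ is an orthonormal wavelet for $A$ if
$$
\{\,|\det A|^{j/2}\,\psi(A^j\cdot-\ell)\ :\ j\in\Z,\ \ell\in\Z^k\,\}
$$
is an orthonormal basis of $L^2(\R^k)$. The simplest examples have the form $\hat\psi=\uno_W$. They arise exactly when $W$ is a \emph{wavelet set}, that is, when $W$ tiles $\R^k$ both under integer translations and under the powers of $A^t$ (see \cite{DL,DLS}). If $A$ is expansive, meaning that all its eigenvalues have modulus greater than one, then every orthonormal wavelet satisfies a fractional form of these two tiling conditions:
\begin{equation}\label{eq intro}
\sum_{\ell\in\Z^k}|\hat\psi(\xi+\ell)|^2=1\qquad\text{and}\qquad \sum_{j\in\Z}|\hat\psi((A^t)^j\xi)|^2=1\qquad\text{for a.e. }\xi .
\end{equation}
The second identity is Calder\'on's formula (see \cite{CCMW}). Thus $|\hat\psi|^2$ resembles a doubly stochastic matrix, and wavelet sets resemble permutation matrices. Larson \cite{Lar} asked whether the support of $\hat\psi$ must contain a wavelet set. Rzeszotnik \cite{Rz} proved this for dyadic wavelets on the line that come from a multiresolution analysis. To our knowledge the general question has remained open, even for $k=1$ and $A=2$; see \cite{BR,BS}. Recently, van Velthoven and Voigtlaender \cite{vVV} found nonexpansive dilations that have orthonormal wavelets but no wavelet sets at all.

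For systems of translates alone, the corresponding matrix analysis is well understood. Benac, Massey and Stojanoff \cite{BMS} extended the Schur--Horn theorem to measurable fields of matrices. With it they determined the possible \emph{fine structures} (fiberwise norms and eigenvalues) of finitely generated Bessel sequences of translates, and they found optimal designs for convex potentials. Their introduction raises the design problem for other structured frames, wavelets among them. Their method solves a finite matrix problem in each fiber and chooses the solutions measurably. Once dilations are present the fibers are no longer independent. They are linked along the orbits of an affine group, and in general there is no measurable way to choose one point in each orbit.

This difficulty is essential. Laczkovich \cite{Lac} showed that the support of a measurable doubly stochastic function need not contain a measurable permutation. Positive results were obtained by Conley and Miller \cite{CM} for certain acyclic graphs. The closest result to ours is due to Bowen, Kun and Sabok \cite{BKS}. They find a measurable perfect matching in every locally finite, measure preserving, hyperfinite, one-ended bipartite graph that carries a strictly positive measurable fractional perfect matching. The graph of a wavelet may have infinite degrees, it need not preserve a finite measure, and we have no control over its ends.

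In this paper we prove a measurable Birkhoff theorem that needs none of these three hypotheses, and that represents the given function exactly as an average of permutations (Theorem \ref{teo birkhoff}). Besides hyperfiniteness, it assumes only that the net flow across each cut of finite capacity is an integer. For the squared moduli of a unitary matrix this flow is a Fredholm index, as in Kadison's theorem on diagonals of projections \cite{Kad}. We deduce that for every Bessel sequence with bound one, generated by translations and an amenable group of dilations, the functions $|\hat\psi_i|^2$ are averages of indicator functions of simultaneous packings (Theorem \ref{teo main}). As a consequence, Larson's question has a positive answer for every expansive dilation in every dimension (Theorem \ref{teo larson}). For the remaining dilations, Calder\'on's formula is exactly the condition under which $|\hat\psi|^2$ is an average of wavelet sets (Theorem \ref{teo calderon}).

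The paper is organized in four further sections. Section \ref{sec prelim} contains the definitions. In Section \ref{sec main} we state the measurable Birkhoff theorem and derive the representation theorem from it. Section \ref{sec appl} gives the applications to wavelets and to optimal designs. The Birkhoff theorem, which accounts for most of the work, is proved in the Appendix (Section \ref{sec app}).

\section{Preliminaries}\label{sec prelim}

\noindent{\bf General notations.}
We write $\T^k=[-1/2,1/2)^k$, $T_\ell\phi=\phi(\cdot-\ell)$ and $\hat\phi(\xi)=\int\phi(y)e^{-2\pi i\langle y,\xi\rangle}dy$. The support $\supp\hat\phi=\{\hat\phi\neq0\}$ is defined up to a null set; no closure is taken. The index set $\I$ is finite or countable. A function $F$ on a measure space is an \emph{average} of functions of a given class if
$$F(x)=\int_0^1F^\omega(x)\,d\omega\qquad\text{for a.e. }x,$$
where $(\omega,x)\mapsto F^\omega(x)$ is measurable and $F^\omega$ belongs to the class for a.e. $\omega$. Any standard probability space may be used in place of $[0,1]$.

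\subsection{Bessel sequences of translates and dilates}

Let $G$ be a countable subgroup of $GL_k(\R)$. For $B\in G$ let $D_B$ be the unitary operator given by $\widehat{D_B\phi}(\xi)=|\det B|^{-1/2}\hat\phi(B^{-1}\xi)$. Given $\Psi=\{\psi_i\}_{i\in\I}$ in $L^2(\R^k)$, set
$$E_G(\Psi)=\{D_BT_\ell\,\psi_i\}_{(B,\ell,i)\in G\times\Z^k\times\I}\,.$$
This sequence is \emph{$1$-Bessel} if $\sum_{B,\ell,i}|\langle\phi,D_BT_\ell\psi_i\rangle|^2\le\|\phi\|^2$ for all $\phi\in L^2(\R^k)$. It is a \emph{Parseval frame} if equality always holds. The trivial group gives the shift generated sequences of \cite{BMS}. The group of powers of $A^t$ gives the wavelet systems for $A$, where we always assume that $A$ has infinite order. In this last case we call $\Psi$ an \emph{orthonormal wavelet} or a \emph{Parseval wavelet} if $E_G(\Psi)$ is an orthonormal basis or a Parseval frame, respectively. The fiber norms and the Calder\'on sum of $\Psi$ are
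$$
\|\Gamma\psi_i(\xi)\|^2=\sum_{\ell\in\Z^k}|\hat\psi_i(\xi+\ell)|^2\qquad\text{and}\qquad
\Delta_\Psi(\xi)=\sum_{i\in\I}\sum_{B\in G}|\hat\psi_i(B\xi)|^2 .
$$
Recall that the integer translates of $\psi_i$ are orthonormal if and only if $\|\Gamma\psi_i\|=1$ a.e.

\begin{fed}
A family $W=\{W_i\}_{i\in\I}$ of measurable subsets of $\R^k$ is a \emph{packing} if, for a.e. $\xi$,
\begin{equation}\label{eq packing}
\sum_{\ell\in\Z^k}\uno_{W_i}(\xi+\ell)\le1\quad(i\in\I)\qquad\text{and}\qquad
\sum_{i\in\I}\sum_{B\in G}\uno_{W_i}(B\xi)\le1 .
\end{equation}
A packing is a \emph{Parseval wavelet set} if the last inequality is an equality a.e. It is a \emph{wavelet set} if all the inequalities are equalities a.e.
\end{fed}

If $\hat\psi_i=\uno_{W_i}$, then Fourier series show that $E_G(\Psi)$ is respectively a $1$-Bessel sequence, a Parseval frame or an orthonormal basis in these three cases.

\subsection{Doubly stochastic functions on hyperfinite relations}\label{subsec rel}

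Let $(V,\mu)$ be a standard probability space and $\cR$ a Borel equivalence relation on $V$ with countable classes. It is \emph{nonsingular} if the union of the classes that meet a null set is null. It is \emph{hyperfinite} if, off a null set, it is the union of an increasing sequence of Borel equivalence relations $\cR_m$ with finite classes. By the theorem of Connes, Feldman and Weiss \cite{CFW}, the orbit relation of a nonsingular action of a countable amenable group is hyperfinite. Hyperfiniteness is preserved by restricting to a Borel subset and by replacing each point by countably many equivalent copies.

A \emph{hyperfinite bipartite space} is a hyperfinite nonsingular $(V,\mu,\cR)$ together with a Borel partition $V=V_0\sqcup V_1$. The points of $V$ are its vertices, and the elements of $\cE=\cR\cap(V_0\times V_1)$ are its edges. A function on $\cE$ defines a matrix on each class, with rows in $V_0$ and columns in $V_1$. A set of edges, or of other objects each lying in one class, is \emph{null} if it lies in a null union of classes. We discard such unions freely. If $\cE$ is not null, we fix a probability measure $\nu$ on $\cE$ with exactly these null sets. To obtain one, enumerate the edges at each $x\in V_0$ in a Borel way, give the $n$-th edge the weight $2^{-n}$, integrate in $x$ and normalize.

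A Borel function $f:\cE\to[0,1]$ is \emph{doubly stochastic} if $\sum_{e\ni v}f(e)=1$ for a.e. $v\in V$, and \emph{substochastic} if these sums are at most $1$. If it also takes values in $\{0,1\}$, we call it a \emph{permutation} or a \emph{partial permutation}, respectively.

For a function $\phi$ on vertices and an edge $e=(x,y)$, put $d\phi(e)=\phi(x)-\phi(y)$. For a real function $h$ on $\cE$ and a subset $X$ of one class, put
$$
\capa_h(X)=\sum_e|h(e)|\,|d\uno_X(e)|\qquad\text{and}\qquad \flux_h(X)=\sum_eh(e)\,d\uno_X(e).
$$
The flux is defined when the capacity is finite.

\begin{fed}
A doubly stochastic function $f$ has \emph{integral flux} if, in a.e. class, $\flux_f(X)\in\Z$ for every subset $X$ with $\capa_f(X)<\infty$.
\end{fed}

For finite $X$ we have $\flux_f(X)=\#(X\cap V_0)-\#(X\cap V_1)$, so the condition only concerns infinite sets.

\begin{exa}[cf. \cite{Lac}]\label{exa lac}
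Let $\alpha$ be irrational. Let $V_0$ and $V_1$ be the quotients of $\R/\Z$ by $t\mapsto-t$ and by $t\mapsto\alpha-t$. Regard each $t$ as an edge joining its two images, let $\cR$ be the relation of connectedness, and let $f=1/2$ on these edges. A permutation supported in $\{f>0\}$ would be a measurable set $M\subset\R/\Z$ whose complement equals both $-M$ and $\alpha-M$. Such a set has measure $1/2$ and is invariant under rotation by $\alpha$, which is impossible. Here the classes are two-sided infinite paths, and a half of such a path has flux $\pm1/2$.
\end{exa}

\section{Existence of packings with prescribed average}\label{sec main}

\subsection{The representation theorem and a measurable Birkhoff theorem}

\begin{teo}[Representation by packings]\label{teo main}
Let $G\subset GL_k(\R)$ be a countable amenable group and let $E_G(\Psi)$ be a $1$-Bessel sequence. Then there are sets $W_i^\omega\subset\R^k$, with $\uno_{W_i^\omega}(\xi)$ measurable in $(\omega,\xi)\in[0,1]\times\R^k$, such that
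\begin{equation}\label{eq average}
|\hat\psi_i(\xi)|^2=\int_0^1\uno_{W_i^\omega}(\xi)\,d\omega\qquad\text{for }i\in\I\text{ and a.e. }\xi,
\end{equation}
and such that for a.e. $\omega$:
\begin{enumerate}
\item $W^\omega=\{W_i^\omega\}_{i\in\I}$ is a packing and $W_i^\omega\subset\supp\hat\psi_i$;
\item $\sum_\ell\uno_{W_i^\omega}(\xi+\ell)=1$ for a.e. $\xi$ such that $\|\Gamma\psi_i(\xi)\|=1$;
\item $\sum_{i,B}\uno_{W_i^\omega}(B\xi)=1$ for a.e. $\xi$ such that $\Delta_\Psi(\xi)=1$.
\end{enumerate}
\end{teo}

We shall deduce this from the next result, which is proved in Section \ref{sec app}.

\begin{teo}[Measurable Birkhoff theorem]\label{teo birkhoff}
On a hyperfinite bipartite space, every doubly stochastic function with integral flux is an average of permutations.
\end{teo}

Theorem \ref{teo birkhoff} applies to operators because of the following form of Kadison's integrality condition \cite{Kad}. Its interpretation as an index is well known (see \cite{Arv,KL}).

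\begin{lem}\label{lem index}
Let $U:\cE\to\mathbb C$ be a Borel function that defines a unitary matrix on a.e. class. Then $f=|U|^2$ is doubly stochastic and has integral flux.
\end{lem}

\begin{proof}
The first assertion is clear. Let $X$ be a subset of a class with $\capa_f(X)<\infty$. Let $P$ and $Q$ be the coordinate projections onto $X\cap V_0$ and $X\cap V_1$, and regard $T=PUQ$ as an operator from the range of $Q$ to the range of $P$. The positive operators
$$P-TT^*=PU(1-Q)U^*P\qquad\text{and}\qquad Q-T^*T=QU^*(1-P)UQ$$
have traces whose sum is $\capa_f(X)$ and whose difference is $\flux_f(X)$. The operators $TT^*$ and $T^*T$ are unitarily equivalent on the orthogonal complements of their kernels. Hence $\flux_f(X)=\dim\ker T^*-\dim\ker T\in\Z$.
\end{proof}

\begin{cor}\label{cor contraction}
On a hyperfinite bipartite space, let $U:\cE\to\mathbb C$ be a Borel function. If $U$ is unitary on a.e. class, then $|U|^2$ is an average of permutations. If $U$ is a contraction on a.e. class, then $|U|^2$ is an average of partial permutations.
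\end{cor}

\begin{proof}
The first claim follows from Lemma \ref{lem index} and Theorem \ref{teo birkhoff}. For the second, add a copy of $V_1$ to the rows and a copy of $V_0$ to the columns. On each class of the resulting hyperfinite bipartite space, consider the unitary Halmos dilation
$$
\begin{pmatrix}U&(1-UU^*)^{1/2}\\(1-U^*U)^{1/2}&-U^*\end{pmatrix}.
$$
Its entries are Borel, because the square roots are given by norm convergent power series. Apply the first claim and restrict the permutations to the upper left block.
\end{proof}

\begin{rem}
Let $u$ be a unitary in the von Neumann algebra of a hyperfinite nonsingular relation, and let $\mathbb E$ be the conditional expectation onto the diagonal subalgebra. For a diagonal element $a$ we have $\mathbb E(uau^*)(x)=\sum_y|u(x,y)|^2a(y)$. By Corollary \ref{cor contraction}, there are elements $\theta_\omega$ of the full group such that $\mathbb E(uau^*)=\int_0^1a\circ\theta_\omega\,d\omega$ for every $a$. When the classes are finite, this is Schur's half of the Schur--Horn theorem for measurable fields in \cite{BMS}.
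\end{rem}

\subsection{Fiberization along affine orbits}

Let $\Lambda\subset\R^k$ be the countable additive group generated by the lattices $B\Z^k$, $B\in G$. It is invariant under $G$.

\begin{lem}\label{lem fiber}
If $E_G(\Psi)$ is $1$-Bessel, then for a.e. $\eta\in\R^k$ and every finitely supported $c:\Lambda\to\mathbb C$,
\begin{equation}\label{eq fiber}
\sum_{i\in\I}\ \sum_{B\in G}\ \sum_{C\in\Lambda/B\Z^k}\Big|\sum_{\lambda\in C}c_\lambda\,\overline{\hat\psi_i(B^{-1}(\eta+\lambda))}\Big|^2\le\sum_{\lambda\in\Lambda}|c_\lambda|^2 .
\end{equation}
In particular, $\Delta_\Psi\le1$ a.e.
\end{lem}

\begin{proof}
If $\hat\phi$ is bounded and compactly supported, then Parseval's identity on $\R^k/B\Z^k$ gives
$$
\sum_{\ell\in\Z^k}|\langle\phi,D_BT_\ell\psi_i\rangle|^2=\int_{\R^k/B\Z^k}\Big|\sum_{\lambda\in B\Z^k}\hat\phi(\eta+\lambda)\,\overline{\hat\psi_i(B^{-1}(\eta+\lambda))}\Big|^2d\eta .
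$$
Fix $c$ and a finite set $G_0\subset G$. Take $\hat\phi=\sum_\lambda c_\lambda\uno_{Z+\lambda}$, where $Z$ is measurable. If the diameter of $Z$ is small enough, then the sets $Z+\lambda$ with $c_\lambda\ne0$ are disjoint. Moreover, for $B\in G_0$ each of them maps injectively into $\R^k/B\Z^k$, and two of the images are disjoint unless the corresponding $\lambda$ are congruent. The Bessel inequality then bounds the integral over $Z$ of the left side of \eqref{eq fiber}, with $G_0$ in place of $G$, by $|Z|\sum|c_\lambda|^2$.

Since $Z$ is an arbitrary set of small diameter, the inequality holds a.e. Let $G_0$ increase to $G$, let $c$ run over the sequences with values in $\mathbb Q+i\mathbb Q$, and pass to arbitrary $c$ by Fatou's lemma. The last claim is the case $c=\uno_{\{0\}}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo main}]
Choose Borel representatives of the $\hat\psi_i$. The affine maps $\xi\mapsto B\xi+\lambda$ form a countable amenable group $\Lambda\rtimes G$. The fixed points of a nontrivial affine map form a null set. So, after removing an invariant null set from $\R^k$, we may assume that this group acts freely and that \eqref{eq fiber} holds at every point.

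Let $\Sigma=\{\Delta_\Psi>0\}$. On each $G$-orbit in $\Sigma$, the function $\sum_i|\hat\psi_i|^2$ is summable and nonzero, so it attains its maximum on a finite set. The lexicographically least maximizers form a Borel set $V_1$ that meets each $G$-orbit in $\Sigma$ exactly once. Let $V_0=\I\times\T^k$. Call two vertices of $V_0\sqcup V_1$ equivalent if their underlying points of $\R^k$ lie in the same orbit of $\Lambda\rtimes G$. With a probability measure equivalent to Lebesgue measure, this is a hyperfinite bipartite space.

By freeness, a coset of $\Z^k$ and a $G$-orbit have at most one common point. Therefore
$$
(i,\xi)\longmapsto e(i,\xi)=\big((i,x),y\big),\qquad\text{where } x\in(\xi+\Z^k)\cap\T^k,\quad y\in G\xi\cap V_1,
$$
is a Borel injection of $\I\times\Sigma$ into $\cE$. It preserves null sets in both directions. Put $U(e(i,\xi))=\overline{\hat\psi_i(\xi)}$, and put $U=0$ on all other edges.

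Consider the affine orbit of a point $\eta$. The set $\eta+\Lambda$ meets each $G$-orbit in it exactly once. Each coset of $\Z^k$ in it equals $B^{-1}(\eta+C)$ for a unique $B\in G$ and a unique $C\in\Lambda/B\Z^k$. Hence, apart from zero columns, the matrix in \eqref{eq fiber} is the matrix of $U$ on this class. Thus $U$ is a contraction on every class.

By Corollary \ref{cor contraction}, $|U|^2$ is an average of partial permutations $M^\omega$. Define
$$W_i^\omega=\{\xi\in\Sigma:\ M^\omega(e(i,\xi))=1\}.$$
Then \eqref{eq average} holds, and the row and column inequalities for $M^\omega$ give \eqref{eq packing}. The two sums in \eqref{eq packing} are at most $1$, and their averages over $\omega$ are $\|\Gamma\psi_i(\xi)\|^2$ and $\Delta_\Psi(\xi)$. Items 2 and 3 now follow from Fubini's theorem. The inclusion in item 1 follows from \eqref{eq average} in the same way.
\end{proof}

\section{Applications: Larson's problem and optimal wavelets}\label{sec appl}

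In this section $G$ is the group of powers of $A^t$, which is amenable.

\subsection{Wavelet sets in the support of a wavelet}

\begin{teo}[Arbitrary dilations]\label{teo calderon}
Let $A$ be invertible and let $\Psi$ be an orthonormal wavelet for $A$. The following conditions are equivalent:
\begin{enumerate}
\item $\Delta_\Psi=1$ a.e.
\item Equation \eqref{eq average} holds with wavelet sets $W^\omega$ such that $W^\omega_i\subset\supp\hat\psi_i$.
\end{enumerate}
In particular, $A$ admits a wavelet set if and only if it admits an orthonormal wavelet, with the same number of generators, that satisfies Calder\'on's formula.
\end{teo}

\begin{proof}
An orthonormal basis is $1$-Bessel, and $\|\Gamma\psi_i\|=1$ a.e. So Theorem \ref{teo main} shows that 1 implies 2. For the converse, average the dilation tiling identity of $W^\omega$ over $\omega$. The last claim follows because a wavelet set defines an orthonormal wavelet with Calder\'on sum $1$.
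\end{proof}

The examples in \cite{vVV} show that condition 2 can fail for nonexpansive $A$. For expansive $A$ we use the following part of the characterization of tight wavelet frames in \cite{CCMW}: \emph{if $A$ is a real expansive matrix and $\Psi$ is a finite Parseval wavelet for $A$, then $\Delta_\Psi=1$ a.e.}

\begin{teo}[Solution of Larson's problem]\label{teo larson}
Let $A$ be a real expansive $k\times k$ matrix and let $\Psi=\{\psi_1,\dots,\psi_n\}$ be an orthonormal wavelet for $A$. Then there are wavelet sets $W^\omega$ such that
$$|\hat\psi_i|^2=\int_0^1\uno_{W_i^\omega}\,d\omega\qquad\text{for }1\le i\le n .$$
In particular, there is a wavelet set $W$ with $W_i\subset\supp\hat\psi_i$ for every $i$. The same statements hold for Parseval wavelets and Parseval wavelet sets.
\end{teo}

\begin{proof}
In both cases $\Delta_\Psi=1$ a.e. Apply Theorem \ref{teo calderon} in the orthonormal case and Theorem \ref{teo main} in the Parseval case.
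\end{proof}

\subsection{Optimal designs}

Given real measurable functions $w_1,\dots,w_N$ on $\I\times\R^k$, define
$$
\sigma(\Psi)=\Big(\sum_{i\in\I}\int_{\R^k}w_j(i,\xi)\,|\hat\psi_i(\xi)|^2\,d\xi\Big)_{1\le j\le N}\in\R^N
$$
whenever these expressions converge absolutely. For a wavelet set $W$, define $\sigma(W)$ with $\uno_{W_i}$ in place of $|\hat\psi_i|^2$. Frequency moments have this form. So do the diagonal entries of a Fourier multiplier in the basis $E_G(\Psi)$, and hence the variances of the wavelet coefficients of a stationary signal.

\begin{cor}
Let $\Psi$ be an orthonormal wavelet with $\Delta_\Psi=1$ a.e., for which $\sigma(\Psi)$ is defined. Then $\sigma(\Psi)$ is a convex combination of at most $N+1$ vectors $\sigma(W)$, where each $W$ is a wavelet set with $W_i\subset\supp\hat\psi_i$. If $\varphi$ is a concave function on a convex set containing these vectors, then one of them satisfies $\varphi(\sigma(W))\le\varphi(\sigma(\Psi))$.
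\end{cor}

\begin{proof}
By Theorem \ref{teo calderon} and Fubini's theorem, $\sigma(\Psi)=\int_0^1\sigma(W^\omega)\,d\omega$. The mean of an integrable random vector in $\R^N$ belongs to every convex set that contains almost all of its values. Carath\'eodory's theorem and concavity finish the proof.
\end{proof}

Thus, for an expansive dilation, a concave cost of $\sigma$ has the same infimum over orthonormal wavelets as over wavelet sets, even when the frequencies are confined to prescribed sets. We do not claim that every average of wavelet sets comes from a wavelet. We also do not know whether amenability is needed in Theorem \ref{teo main}.

\section{Appendix}\label{sec app}

Here we prove Theorem \ref{teo birkhoff}. Two ideas come from Bowen, Kun and Sabok \cite{BKS}: to pass to extreme points with values in $\{0,\frac12,1\}$, and to reduce the set where the value is $\frac12$ by adding many cycles with random signs. In the present generality the extreme points require a different analysis. The flux condition takes the place of one-endedness, and a variational principle preserves the prescribed average.

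We work on a hyperfinite bipartite space and fix Borel linear orders on $V$ and $\cE$. They make every choice among finitely many configurations in an $\cR_m$-class a Borel choice. For the standard facts on Borel selections see \cite[\S18]{Kec}. We view sets of edges as graphs, and a \emph{line} is a two-sided infinite simple path.

A real Borel function $h$ on $\cE$ is \emph{balanced} if $\sum_{e\ni v}h(e)=0$, with absolute convergence, at a.e. vertex $v$. If $h(x,y)$ is read as a flow from $x$ to $y$, this is the conservation law. In particular, $\flux_h(X)=0$ for finite $X$. Alternating signs along a cycle or a line are balanced. A doubly stochastic function is \emph{half-integral} if its values lie in $\{0,\frac12,1\}$.

\subsection{Reduction to half-integral functions}

A \emph{bridge} of a graph $H$ is an edge that lies on no cycle. If $v$ is an endpoint of a bridge $e$, let $H(e,v)$ be the component of $v$ in $H\setminus\{e\}$. The next lemma is a form of the selection of ends in amenable trees (cf. \cite{Ada}).

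\begin{lem}\label{lem sides}
Let $H\subset\cE$ be Borel. There is a Borel function $p(e,v)\in[0,1]$, defined for the bridges $e$ of $H$ and their endpoints $v$, such that in a.e. class:
\begin{enumerate}
\item $p(e,x)+p(e,y)=1$ if $e=(x,y)$;
\item $\sum_jp(e_j,v_j)\le1$ whenever the $H(e_j,v_j)$ are finitely many disjoint subsets of one component of $H$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $s_m(v)$ be the least vertex that lies both in the $\cR_m$-class and in the $H$-component of $v$. Put $p_m(e,v)=1$ if $s_m(v)\in H(e,v)$, and $p_m(e,v)=0$ otherwise. On any finite subset of a component, $s_m$ is constant for large $m$. Hence each instance of 1 and 2 holds for $p_m$ when $m$ is large. By weak compactness in $L^2$ and Mazur's lemma, there are convex combinations of the tails of $(p_m)$ that converge a.e. Take $p$ to be their limit.
\end{proof}

\begin{rem}\label{rem kinds}
Suppose that a line in $H$ contains bridges arbitrarily far in both directions. Traverse it in one direction, and record at each bridge the value of $p$ at the forward endpoint. By Lemma \ref{lem sides}, this sequence is non-increasing. Reversing the direction replaces each value $q$ by $1-q$. So there are three kinds of such lines.
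\begin{enumerate}
\item[(a)] The sequence is not constant. Its jumps are summable, so the largest jump occurs finitely often. The least bridge involved in a largest jump is a distinguished edge of the line.
\item[(b)] The sequence is a constant different from $\frac12$. The direction in which this constant exceeds $\frac12$ is a distinguished direction of the line.
\item[(c)] The sequence is identically $\frac12$.
\end{enumerate}
\end{rem}

\begin{pro}\label{pro half}
Every doubly stochastic function $f$ is an average of half-integral ones.
\end{pro}

\begin{proof}
The substochastic functions form a bounded convex subset $K$ of $L^2(\nu)$, which is closed by Fatou's lemma. So $K$ is weakly compact and metrizable. By Choquet's theorem, $f$ is an average of extreme points of $K$; a jointly measurable version exists because $L^2(\nu)$ is separable. The vertex sums of these extreme points are at most $1$ and have average $1$. Hence almost all of them are doubly stochastic.

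Let $g$ be a doubly stochastic extreme point. We show that it is half-integral. Put $r=\min(g,1-g)$ and $H=\{r>0\}$. If $h$ is balanced and $|h|\le r$, then $g\pm h\in K$. Therefore
\begin{equation}\label{eq extreme}
h\text{ balanced and }|h|\le r\quad\Longrightarrow\quad h=0\ \text{ a.e.}
\end{equation}
In each $\cR_m$-class that contains a cycle of $H$, choose one and put on it alternating signs times the minimum of $r$ on the cycle. By \eqref{eq extreme}, these classes form a null set. So we may assume that $H$ is a forest. Let $p$ be given by Lemma \ref{lem sides}.

We next decompose $r$ into lines. The number $r(e)$ is the distance from $g(e)$ to $\Z$, and the values of $g$ at a vertex add up to $1$. Hence
$$r(e)\le\sum_{e'\ni v,\ e'\ne e}r(e')\qquad\text{for }v\in e .$$
Let $Y=\{(e,t):0\le t<r(e)\}$, with Lebesgue measure on each of these intervals. At a vertex $v$ of $H$, place the intervals of the edges at $v$ one after another on a circle of length $\sum_{e\ni v}r(e)$, following a Borel enumeration. Each interval occupies at most half of the circle. So the antipodal map is a measure preserving involution that moves every point to the interval of a different edge.

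Doing this on $V_0$ and on $V_1$ gives two Borel involutions $\iota_0,\iota_1$ of $Y$. Since $H$ is a forest, each orbit of the group they generate projects bijectively onto the edges of a line in $H$. If $s:Y\to\{0,\pm1\}$ is Borel and $s\circ\iota_0=s\circ\iota_1=-s$, then
$$h_s(e)=\int_0^{r(e)}s(e,t)\,dt$$
is balanced and $|h_s|\le r$. Thus $h_s=0$ a.e. We use this to exclude the first two kinds of lines in Remark \ref{rem kinds}.

For an edge $e$, let $Y_e$ consist of the points whose line is of kind (a) with distinguished edge $e$. Let $s_e$ vanish off $Y_e$, alternate along the orbits in $Y_e$, and equal $1$ at the points of $Y_e$ above $e$. For each Borel set $J\subset\cE$, the function $\sum_{e\in J}s_e$ is an admissible $s$. Hence $\sum_{e\in J}h_{s_e}(u)=0$ for a.e. edge $u$, and the sum converges absolutely. Let $J$ run through a countable algebra generating the Borel sets. We get $h_{s_e}(u)=0$ for all $e$ and $u$ in a.e. class. Now $h_{s_e}(e)$ is the measure of the part of $Y_e$ above $e$, and the orbit of this part is $Y_e$. So every $Y_e$ has measure zero, in a.e. class.

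On the points whose line is of kind (b), put $s(e,t)=\sgn(p(e,x)-\frac12)$ for $e=(x,y)$. Put $s=0$ elsewhere. This function alternates along orbits, and its nonzero values above a given edge all agree. Since $h_s=0$, these points also have measure zero.

It follows that a.e. edge of $H$ lies on a line of kind (c), so $p=\frac12$ a.e. By item 2 of Lemma \ref{lem sides}, the degrees in $H$ are at most two. Thus the components of $H$ are lines, and along each of them $g$ alternates between two values $a$ and $1-a$. Finally, $r\cdot\sgn(g-\frac12)$ is balanced, so \eqref{eq extreme} gives $g=\frac12$ on $H$.
\end{proof}

\subsection{Large balanced perturbations}

The next proposition is the only step that uses the flux condition.

\begin{pro}\label{pro large}
Let $f$ be doubly stochastic with integral flux, let $g$ be half-integral, and assume that $L=\{g=\frac12\}$ is not null. Then for every $N>0$ there is a balanced function $h$ such that
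\begin{equation}\label{eq large}
h\text{ is bounded on }L,\qquad |h|\le f+g\ \text{ off }L,\qquad \int_L|h|\,d\nu\ge N .
\end{equation}
\end{pro}

\begin{proof}
Put $\kappa=f+g$. Unless another graph is named, paths and components refer to the graph $\{\kappa>0\}$. By intersecting each $\cR_m$ with the relation of connectedness, we may assume that the $\cR_m$-classes increase to the components. Let $V(L)$ be the set of endpoints of edges of $L$. Each of its vertices has degree two in $L$.

Suppose that a non-null family of components of $L$ carries alternating signs, chosen in a Borel way. Then a large multiple of these signs satisfies \eqref{eq large}. So from now on we assume:
\begin{enumerate}
\item[(O)] No non-null family of components of $L$ carries Borel alternating signs.
\end{enumerate}
A direction on a line determines alternating signs, by giving the sign $+$ to the edges traversed from $V_0$ to $V_1$. A distinguished edge determines them too. Therefore (O) implies:
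\begin{enumerate}
\item[(R)] On no non-null family of components of $L$ can one choose, in a Borel way, a direction or a nonempty finite set of vertices or edges.
\end{enumerate}
In particular, a.e. component of $L$ is a line. For the rest of the proof, ``line'' means one of these. Also, for a.e. line, a given Borel set that meets the line is unbounded on it in both directions. Otherwise its one or two extreme elements would contradict (R).

\medskip\noindent{\bf Case 1: a non-null set of components contain at least two lines.}

A \emph{rung} is a finite path that joins two different lines and has no interior vertex in $V(L)$. Every component with at least two lines contains a rung. So, for some $m_0$ and $\delta>0$, a non-null set of $\cR_{m_0}$-classes contain a rung on which $\kappa\ge\delta$. Choose one in each such class. This gives a Borel family of vertex-disjoint rungs. Let $L_0$ be the union of the lines that they touch. Then $\nu(L_0)>0$, and by (R) a.e. line in $L_0$ touches infinitely many of them.

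Fix $n\in\N$. We first colour the chosen rungs with $n$ colours. Given $b\in\N$, take a finite Borel partition of the rungs so fine that, outside a subset of $L_0$ of measure $\nu(L_0)/4$, every line touches at least $b$ pieces. Colour the pieces independently and uniformly. A line that touches $b$ pieces misses some colour with probability at most $n(1-1/n)^b$. For large $b$ we obtain a Borel colouring for which the lines that touch all colours form a set $L_1$ with $\nu(L_1)\ge\nu(L_0)/2$. Let $H_j$ be the union of $L$ and the rungs of colour $j$.

We claim that a.e. edge of $L_1$ lies on a cycle of $H_j$. Call a line \emph{split} if it contains a bridge of $H_j$. By (R), a.e. split line contains bridges arbitrarily far in both directions and is of kind (c) in Remark \ref{rem kinds}.

Suppose that two split lines lie in one component of $H_j$. Join them by a finite path. Beyond this path, choose two bridges of the first line, one in each direction, and one bridge of the second line. The sides of these three bridges that do not contain the path are disjoint, and each has $p=\frac12$. This contradicts Lemma \ref{lem sides}. So a.e. component of $H_j$ has at most one split line.

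Now let $\gamma\subset L_1$ be split, and let $\gamma'$ be a line joined to it by a rung of colour $j$. All the rungs of colour $j$ from $\gamma'$ to $\gamma$ end between the same two consecutive bridges of $\gamma$, since otherwise a bridge would lie on a cycle. So there are finitely many of them. As $\gamma$ is determined by $\gamma'$, their endpoints give a Borel choice of a nonempty finite subset of $\gamma'$. By (R), such lines $\gamma'$ form a null set. Hence so do the split lines in $L_1$, and the claim is proved.

Choose $m$ and $L_2\subset L_1$ with $\nu(L_2)\ge\nu(L_0)/4$ such that, for each $j$, every edge of $L_2$ lies on a cycle of $H_j$ within one $\cR_m$-class. In each $\cR_m$-class $F$, and independently for $1\le j\le n$, choose a uniformly random subgraph of $H_j|_F$ with all degrees even. Since the degrees in $H_j$ are at most three, it is a disjoint union of cycles. Put alternating signs on these cycles, multiply by an independent random sign, and call the result $h_j$.

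For $e\in L_2$, symmetric difference with a cycle through $e$ shows that $h_j(e)\neq0$ with probability $\frac12$. The variables $h_j(e)$ are independent and symmetric. So their sum $S$ satisfies $\mathbb ES^2=n/2$ and $\mathbb ES^4\le n^2$, and H\"older's inequality gives $\mathbb E|S|\ge\sqrt n/3$.

No independence between different classes is needed. We can therefore generate the finitely many outcomes in every class from one common uniform variable in $[0,1]$. By Fubini's theorem, for some value of this variable the balanced function $h=\delta\sum_jh_j$ satisfies
$$\int_L|h|\,d\nu\ge\delta\,\nu(L_0)\sqrt n/12 .$$
It is bounded by $\delta n$ on $L$. Since the rungs are disjoint, it is bounded by $\kappa$ off $L$. As $\delta$ and $L_0$ do not depend on $n$, this proves \eqref{eq large}.

\medskip
In the remaining cases we restrict to the components that contain exactly one line, and we put $h=0$ elsewhere. The \emph{cost} of a subset $X$ of such a component is $\sum_{u\notin L}\kappa(u)|d\uno_X(u)|$. For $e=(x,y)\in L$, let $S_e$ be the vertex set of the half-line of $L\setminus\{e\}$ that contains $x$. Let $c(e)\in[0,\infty]$ be the least cost of a set $X$ with $X\cap V(L)=S_e$. The minimum is attained, by compactness and Fatou's lemma.

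We also need a finite version of this problem. Choose a Borel map $\pi$ that sends each vertex to a vertex of the line in its component and fixes $V(L)$. Refine $\cR_m$ by requiring in addition that the segment from $\pi(v)$ to $\pi(v')$ lie in one $\cR_m$-class. The refined classes still increase to the components, and each meets $V(L)$ in a segment or not at all. We keep the name $\cR_m$ for the refined relations.

If $e\in L$ lies inside an $\cR_m$-class $F$, define $c_m(e)$ like $c(e)$, using only the vertices and edges inside $F$. Otherwise put $c_m(e)=0$. Then $c_m(e)$ increases to $c(e)$. Indeed, restricting an admissible set does not increase its cost, and a limit point of the finite minimizers is admissible and has cost at most $\lim_mc_m(e)$.

\medskip\noindent{\bf Case 2: $c=\infty$ on a non-null subset of $L$.}

Let $F$ be an $\cR_m$-class that meets $V(L)$ in the segment $v_0,\dots,v_n$, with edges $e_1,\dots,e_n$. We claim that there is a balanced $h$ on the edges inside $F$ such that $|h|\le\kappa$ off $L$ and $|h(e_j)|=c_m(e_j)$ for all $j$. This is a special case of the locking theorem of Karzanov and Lomonosov, and we give a direct proof.

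Put $\phi_0(v_j)=j$. A function $h$ is balanced if and only if $\sum_uh(u)\,d\phi(u)=0$ for all $\phi:F\to\R$. So linear programming duality gives
$$
\max_h\ \sum_{j=1}^nh(e_j)\,d\phi_0(e_j)=\min_\phi\ \sum_{u\notin L}\kappa(u)\,|d\phi(u)| .
$$
Here all edges lie inside $F$, the function $h$ is balanced with $|h|\le\kappa$ off $L$, and $\phi$ extends $\phi_0$. The sum on the right is the integral over $t\in\R$ of the cost in $F$ of $\{\phi>t\}$. For $j-1<t<j$ this cost is at least $c_m(e_j)$. So the maximum is at least $\sum_jc_m(e_j)$. On the other hand, $h$ has zero flux across a minimizing set for $e_j$, which gives $|h(e_j)|\le c_m(e_j)$. The claim follows.

Use the lexicographically least such $h$ in each class with at most $m'$ vertices, and put $h=0$ on all other edges. The result is bounded on $L$. If $m$ and then $m'$ are large, monotone convergence gives $\int_L|h|\,d\nu\ge N$.

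\medskip\noindent{\bf Case 3: $c<\infty$ a.e. on $L$.}

\smallskip\noindent\emph{Step 1: unique minimizers.}
Let $(J_n)_{n\ge1}$ be a countable algebra that generates the Borel subsets of $\cE$. For $t\in[0,1]^\N$ put $\kappa_t=\kappa\cdot(1+\sum_n2^{-n}t_n\uno_{J_n})$. Let $c^t(e)\le2c(e)$ be the least cost computed with $\kappa_t$. It is Borel in $(t,e)$, being a limit of finite minima, and it is concave in each $t_n$. By Fubini's theorem we can fix $t\in(0,1)^\N$ at which all its partial derivatives exist for a.e. $e$.

If $X$ is a minimizer for this $t$, then its cost is an affine function of $t_n$ that touches $c^t(e)$ from above. Hence
$$\frac{\partial c^t(e)}{\partial t_n}=2^{-n}\sum_{u\in J_n\setminus L}\kappa(u)\,|d\uno_X(u)|\qquad\text{for every }n .$$
So any two minimizers define the same finite measure on the edges, and they have the same boundary edges. They agree on the line, and the component is connected, so they are equal.

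From now on costs are computed with $\kappa_t$. Costs are invariant under taking complements in the component. Thus each half-line $S$ has a unique minimizer $X(S)$, and complementary half-lines have complementary minimizers. The set $X(S)$ is the pointwise limit of the finite minimizers, so it depends on $S$ in a Borel way.

\smallskip\noindent\emph{Step 2: disjoint connected cells.}
Let $S'\subset S$ be half-lines. The sets $X(S)\cap X(S')$ and $X(S)\cup X(S')$ are admissible for $S'$ and $S$, respectively. The sum of their costs is at most the sum of the costs of $X(S)$ and $X(S')$. By uniqueness, $X(S')\subset X(S)$.

For $v\in V(L)$, let $S$ be a half-line starting at $v$, and put
$$C_v=X(S)\setminus X(S\setminus\{v\}).$$
Both choices of $S$ give the same set. The cells $C_v$ are pairwise disjoint, $C_v\cap V(L)=\{v\}$, and $\capa_\kappa(C_v)<\infty$.

Each cell is connected. Otherwise, let $Z$ be a component of $C_v$ that does not contain $v$. Let $a$ and $b$ be the total $\kappa_t$-weights of the edges from $Z$ to $X(S\setminus\{v\})$ and to the complement of $X(S)$, respectively. Removing $Z$ from $X(S)$ changes its cost by $a-b$. Adding $Z$ to $X(S\setminus\{v\})$ changes its cost by $b-a$. By uniqueness both changes are positive, which is absurd.

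\smallskip\noindent\emph{Step 3: some cells have nonzero flux.}
The function $z=f-g$ is balanced, and $|z|\le\kappa$. For $e\in L$ put $\theta(e)=\flux_z(X(S_e))$. The $f$-flux of $X(S_e)$ is an integer, by hypothesis. Its $g$-flux lies in $\frac12+\Z$, because $e$ is its only boundary edge in $L$. Therefore $\theta(e)\ne0$.

If $e$ and $e'$ are the two edges of $L$ at $v$, then $\uno_{X(S_e)}+\uno_{X(S_{e'})}=1\pm\uno_{C_v}$ on the component. Hence
$$\theta(e)+\theta(e')=\pm\flux_z(C_v).$$
If the right side vanished a.e., then $\sgn\theta$ would give alternating signs on $L$, contradicting (O). So $\flux_z(C_v)\neq0$ for a non-null set of vertices $v$.

\smallskip\noindent\emph{Step 4: such cells carry a flow to infinity.}
Let $\delta(v)$ be the infimum, over the finite sets $Z$ with $v\in Z\subset C_v$, of the total $\kappa$-weight of the edges from $Z$ to $C_v\setminus Z$. Suppose that $\delta(v)=0$, and take sets $Z_n$ for which these weights tend to $0$. Any given edge of positive weight inside $C_v$ is then a boundary edge of $Z_n$ for only finitely many $n$. Since $C_v$ is connected, $\uno_{Z_n}\to\uno_{C_v}$ pointwise. Dominated convergence on the edges that leave $C_v$ gives
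$$\flux_z(C_v)=\lim_n\flux_z(Z_n)=0 .$$
By Step 3, there is therefore $\delta>0$ such that $D=\{v\in V(L):\delta(v)\ge\delta\}$ is not null.

Let $v\in D$. For a finite set $Z$ with $v\in Z\subset C_v$, the max-flow min-cut theorem gives a flow of strength $\delta$ from $v$ to $C_v\setminus Z$, bounded by $\kappa$. Let $Z$ increase to $C_v$ and take a limit point. The conservation law passes to the limit, because $\kappa$ is summable at each vertex. After a change of sign if necessary, we obtain a function $d_v$ on the edges inside $C_v$ such that
$$
|d_v|\le\kappa,\qquad\sum_{u\ni v}d_v(u)=\delta,\qquad\sum_{u\ni v'}d_v(u)=0\quad\text{for }v'\neq v .
$$
These conditions define a Borel set with nonempty compact sections. So $d_v$ can be chosen in a Borel way \cite[Theorem 18.18]{Kec}.

\smallskip\noindent\emph{Step 5: the perturbation.}
The $\cR_m$-classes cut each line into finite segments. For an edge $e$ of a segment, count the vertices of $D$ in the segment on each side of $e$. Let $n_m(e)$ be the minimum of these two numbers and $m$. Put $n_m=0$ on the edges of $L$ between segments. Define $h=\pm\delta\,n_m$ on $L$, with signs that alternate along each segment.

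The sum of $h$ at a vertex $v\in V(L)$ is $0$ if $v\notin D$, and it is $0$ or $\pm\delta$ if $v\in D$. Cancel each nonzero sum by adding $\mp d_v$. The resulting function $h$ is balanced and is bounded by $\delta m$ on $L$. Since the cells are disjoint, it is bounded by $\kappa$ off $L$. By (R), $n_m\to\infty$ on a.e. line that meets $D$. So \eqref{eq large} holds for large $m$.
\end{proof}

\subsection{The variational argument: proof of Theorem \ref{teo birkhoff}}

We use Ekeland's principle \cite{Eke} in the following form. If $\Phi$ is continuous and bounded below on a nonempty complete metric space $(\cX,\rho)$, then there is $g\in\cX$ such that $\Phi(g')\ge\Phi(g)-\rho(g,g')$ for all $g'\in\cX$.

\begin{proof}[Proof of Theorem \ref{teo birkhoff}]
Let $f$ be doubly stochastic with integral flux. Let $(\Omega,\mathbb P)$ be a product of uncountably many copies of $[0,1]$, with the product $\sigma$-algebra. A measurable function on $\Omega\times\cE$ depends on only countably many coordinates of $\Omega$. So unused independent coordinates are always available.

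Let $\cX\subset L^1(\mathbb P\times\nu)$ consist of the functions $g$ such that $g(\omega,\cdot)$ is half-integral for a.e. $\omega$ and $\int g(\omega,\cdot)\,d\mathbb P=f$. By Proposition \ref{pro half}, $\cX$ is not empty. It is also closed. Indeed, a limit takes values in $\{0,\frac12,1\}$, has average $f$, and is substochastic by Fatou's lemma. Its vertex sums have average $1$, so it is doubly stochastic.

The functional $\Phi(g)=(\mathbb P\times\nu)\{g=\frac12\}$ is $2$-Lipschitz on $\cX$. Take $g\in\cX$ such that
\begin{equation}\label{eq ekeland}
\Phi(g')\ge\Phi(g)-\|g'-g\|_1\qquad\text{for all }g'\in\cX .
\end{equation}
Let $\Omega_0$ be the product of countably many coordinates that determine $g$. It is a standard probability space. If $\Phi(g)=0$, then $g$ represents $f$ as an average of permutations, and we are done.

Suppose that $L=\{g=\frac12\}$ has positive measure. The space $\Omega_0\times V$, whose classes are the sets $\{\omega\}\times O$ with $O$ a class of $\cR$, is a hyperfinite bipartite space. On it, $f$ has integral flux and $g$ is half-integral. Let $h$ be given by Proposition \ref{pro large} with $N=11$, and put
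$$g_\pm=(1-\varepsilon)\,g+\varepsilon f\pm\varepsilon h .$$
Off $L$ we have $g_\pm\ge(1-2\varepsilon)g$. On $L$ we have $g_\pm\ge\frac12(1-\varepsilon)-\varepsilon\sup_L|h|$. So both functions are doubly stochastic if $\varepsilon>0$ is small.

Use one new coordinate of $\Omega$ to choose the sign with equal probabilities. Use another to represent the chosen function as an average of half-integral functions, by Proposition \ref{pro half}. This gives a half-integral $g'$ whose average in the last coordinate is $g_\pm$. Its average over all of $\Omega$ is $(1-\varepsilon)f+\varepsilon f=f$, so $g'\in\cX$.

Write $\|g'-g\|_1=a+b$, where $a$ is the integral off $L$ and $b$ is the integral on $L$. Off $L$ we have $g\in\{0,1\}$, so $|g'-g|$ is an affine function of $g'\in[0,1]$. Its average in the last coordinate is therefore $|g_\pm-g|$, which is at most $3\varepsilon$. On $L$, Jensen's inequality shows that this average is at least $|g_\pm-g|\ge\varepsilon(|h|-1)$. Hence
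$$a\le3\varepsilon\qquad\text{and}\qquad b\ge10\,\varepsilon .$$
The set where $g=\frac12$ and $g'\ne\frac12$ has measure $2b$. The set where $g\neq\frac12$ and $g'=\frac12$ has measure at most $2a$. Thus $\Phi(g')\le\Phi(g)-2b+2a$. Together with \eqref{eq ekeland}, this gives $b\le3a\le9\varepsilon$, a contradiction. So $\Phi(g)=0$.
\end{proof}

\end{document}
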